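\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newenvironment{pf}{\par\noindent\emph{Proof:}\ }{\hfill$\blacksquare$\par\medskip}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\alt}{\mathrm{alt}}

\begin{document}

\title{Rapid Mixing of Local Complementation:\\ Flat Spectra, LC-Orbits and Euler Tours}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random Local Complementation is shown to mix rapidly on the orbit of every graph. The Laplacian of an orbit has no eigenvalue strictly between $0$ and $1$, and this bound is attained. The same bound is proved for Kotzig's reversal walk on the Euler tours of an arbitrary undirected multigraph, so that this walk also mixes in polynomial time. Fully polynomial randomised approximation schemes follow for the number of flat spectra of a quadratic boolean function, the size of its orbit, its interlace polynomials on an interval, and the number of Euler tours.
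\end{abstract}

\section{Introduction}

A quadratic boolean function $p({\bf x})=\sum_{j<k}\Gamma_{jk}x_jx_k$ of $n$ variables is described by a simple graph $G$ with adjacency matrix $\Gamma$. Its generalised bent properties are measured using the three kernels
$$ I=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
H=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad
N=\frac1{\sqrt2}\begin{pmatrix}1&\iota\\1&-\iota\end{pmatrix},\qquad \iota^2=-1 . $$
A word $U\in\{I,H,N\}^n$ stands for the transform $U_1\otimes\cdots\otimes U_n$, and the \emph{spectrum} of $p$ with respect to (w.r.t.) $U$ is the vector $U(-1)^p$. If all its entries have magnitude one, we call the spectrum, and also $U$, \emph{flat}.

\emph{Local Complementation} (LC) at a vertex $v$ exchanges edges and non-edges among the neighbours of $v$, giving a graph $G*v$. The labelled graphs reachable from $G$ in this way form its \emph{LC-orbit}, $\Orb(G)$. Riera and Parker \cite{RP1} expressed flatness as a rank condition and located the LC-orbit among the flat spectra. The sequel \cite{RP2} enumerates the flat spectra for special families of functions.

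For a general graph both sets can be exponentially large, and the natural way to explore them is to apply LC at random. In this paper we show that this always works. For every $G$, and every real function $F$ on $\Orb(G)$ with mean $\bar F$,
\begin{equation}\label{main}
\sum_{G'\in\Orb(G)}\bigl(F(G')-\bar F\bigr)^2\ \le\ \frac12\sum_{G'\in\Orb(G)}\ \sum_{v=1}^n\bigl(F(G')-F(G'*v)\bigr)^2 .
\end{equation}
The constant is best possible for every $n\ge3$. As a result, $O(n^2)$ random LC operations produce an almost uniform member of any orbit.

\subsection{The Quantum Context}

The vector $2^{-n/2}(-1)^p$ is the \emph{graph state} of $G$, and $\Orb(G)$ lists the graph states that are equivalent to it under local Clifford operations \cite{VDM}. Bouchet showed how to test membership of an orbit efficiently, and related the size of the orbit to the number of what we call flat transforms \cite{Bou93}. A polynomial-time test for the coarser local unitary equivalence has been given recently \cite{Zha}. Much less is known about the shape of an orbit. Adcock et al.\ \cite{AMDS} mapped the orbits of small graphs by computer, and Dahlberg, Helsen and Wehner \cite{DHW} proved that computing $|\Orb(G)|$ exactly is \#P-complete. Inequality (\ref{main}) says that no orbit has a bottleneck.

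\subsection{The Graphical Context}

LC originates in Kotzig's work on Euler tours \cite{Kot}. If a tour visits a vertex twice, then reversing the part between the two visits gives another tour, and any two tours are connected by such reversals \cite{Kot,AK}. In a $4$-regular graph, a reversal acts as LC on the graph which records the interlacing of the vertices along the tour.

Euler tours of directed graphs are counted by a determinant. For undirected graphs exact counting is \#P-complete \cite{BW}, even when all degrees are four \cite{GS}, and it has been a long-standing question whether random reversals mix in polynomial time. Tetali and Vempala \cite{TV} studied this walk for graphs of small degree, but their analysis was found to contain a gap (see \cite{GS}). Polynomial-time algorithms were later obtained for special classes, such as generalised series-parallel graphs \cite{CCM}. We prove rapid mixing for all Eulerian multigraphs, with no restriction on the degrees. To our knowledge no polynomial bound was previously established, either for this walk or for the LC walk.

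\subsection{The Boolean Context}

The bent$_4$, I-bent and I-bent$_4$ criteria of \cite{RP1} concern flat spectra w.r.t.\ $\{H,N\}^n$, $\{I,H\}^n$ and $\{I,H,N\}^n$, respectively. More generally, the distribution of the peak power over the last two sets is recorded by the interlace polynomials of $G$ \cite{ABS,AH,RP3}. We establish the following.
\begin{center}
The LC walk has eigenvalue gap at least $1/n$ on every orbit (Theorem \ref{thmLC}).\\
Kotzig's walk has gap at least $2/m$ on every Eulerian multigraph with $m$ edges (Theorem \ref{thmEuler}).\\
Transforms whose peak power is below a given bound can be sampled efficiently (Theorem \ref{thmW}).\\
Flat spectra, LC-orbits and Euler tours can be counted approximately (Theorem \ref{thmCount}).
\end{center}

The closest earlier results concern matroids. When $G$ is bipartite, the flat transforms in $\{I,H\}^n$ are the bases of a binary matroid, and these can be sampled by the theorem of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}. Anari \cite{Ana} introduced a `flip--repair' walk for directed Euler tours, where the measure is given by real determinants, and the walk of Section \ref{secW} is of the same kind. We also understand that an approximation scheme for the common bases of two matroids has been announced \cite{OAI}. Flat transforms are common bases of a binary matroid and a partition matroid, so such a scheme gives another route to the existence of counting algorithms like those of Theorem \ref{thmCount}. Our main results are the eigenvalue bounds, and none of our proofs depends on these works.

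\subsection{Paper Overview}

Section \ref{secFlat} describes how the peak power varies when one or two kernels are changed, and lifts LC to the flat transforms. This material is essentially Bouchet's theory of isotropic systems \cite{Bou87,Bou88}, and proofs are included. Section \ref{secGap} proves (\ref{main}). We follow the discrete Bochner method \cite{BCDP}, which bounds the gap of a Laplacian $L$ by expanding $\|LF\|^2$. For LC the expansion contains many negative terms, because operations at adjacent vertices do not commute. The new point is that these terms combine into perfect squares, one for each transform that just fails to be flat. Section \ref{secEuler} treats Euler tours, Section \ref{secW} treats subsets of $\{I,H,N\}^n$, and Section \ref{secCount} derives the counting results. Two standard arguments are placed in the appendices.

The \emph{gap} of a reversible Markov chain is one minus its second largest eigenvalue. The \emph{lazy} version of a chain stays where it is with probability $\frac12$ at each step. If the gap is at least $\gamma$ and the least stationary probability is $\mu_{\min}$, then, from any start, the total variation distance from stationarity after $t$ lazy steps is at most \cite[Ch.~12]{LP}
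\begin{equation}\label{mix}
\mu_{\min}^{-1/2}\,e^{-\gamma t/2}.
\end{equation}

\section{Local Complementation (LC) and Flat Spectra}\label{secFlat}

\subsection{Spectra in terms of the adjacency matrix}

\begin{df}
For $U\in\{I,H,N\}^n$, obtain $\Gamma_U$ from $\Gamma$ by deleting row and column $j$ whenever $U_j=I$, and putting a $1$ at position $(j,j)$ whenever $U_j=N$. Let $\nu(U)$ be the nullity of $\Gamma_U$ over $\GF(2)$, with $\nu(I\cdots I)=0$.
\end{df}

\begin{lem}\label{peak}\cite{RP1,RP3}
Every nonzero entry of $U(-1)^p$ has squared magnitude $2^{\nu(U)}$. In particular, $U$ is flat iff $\nu(U)=0$.
\end{lem}
\begin{pf}
Let $J=\{j:U_j\ne I\}$. An entry has the form $2^{-|J|/2}\sum_{{\bf x}\in\GF(2)^J}\psi({\bf x})$, where $|\psi|=1$ and
$\psi({\bf x}+{\bf k})\overline{\psi({\bf x})}=\psi({\bf k})\overline{\psi({\bf 0})}(-1)^{{\bf x}^T\Gamma_U{\bf k}}$.
Its squared magnitude is therefore the sum of $\psi({\bf k})\overline{\psi({\bf 0})}$ over the kernel of $\Gamma_U$. The summand is a character of the kernel, so the sum is $0$ or $2^{\nu(U)}$. By unitarity the mean squared magnitude is $1$, which gives the last claim.
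\end{pf}

Give $V=\GF(2)^2$ the form $\langle(x,z),(x',z')\rangle=xz'+zx'$, and sum this form over the positions of $V^n$. We identify the three \emph{letters} with the nonzero elements of $V$, by $I=(0,1)$, $H=(1,0)$, $N=(1,1)$. The additive code of $G$ is
$$ C=\bigl\{\,\bigl((x_j,(\Gamma{\bf x})_j)\bigr)_{j=1}^n\ :\ {\bf x}\in\GF(2)^n\bigr\}\subset V^n . $$
It has dimension $n$, and $C=C^\perp$ because $\Gamma$ is symmetric. Put
$$ K(U)=\{c\in C:\ c_j\in\{0,U_j\}\ \ \forall j\},\qquad S(U)=\{j:\ c_j\ne0\mbox{ for some }c\in K(U)\}. $$
Comparing with the definition of $\Gamma_U$ gives $\dim K(U)=\nu(U)$.

\subsection{Lines and Planes}

The \emph{$i$-line} through $U$ consists of the three words that agree with $U$ outside position $i$. The \emph{$ij$-plane} consists of the nine words that agree with $U$ outside positions $i$ and $j$. Square brackets denote the indicator of a condition.

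\begin{lem}\label{planes}
Consider a line or a plane, with free positions $J$. The space $K_0=\{c\in K(U):c_j=0\ \forall j\in J\}$ is the same for all its points $U$. Let $\nu_0=\dim K_0$.
\begin{enumerate}
\item[(a)] On an $i$-line there is a letter $a$ such that $\nu(U)=\nu_0+[U_i=a]$. The point with $U_i=a$, called the \emph{top} of the line, is the only one with $i\in S(U)$. At the other two points $K(U)=K_0$.
\item[(b)] An $ij$-plane is of one of two types. It is \emph{split} if there are letters $a,b$ with
$$\nu(U)=\nu_0+[U_i=a]+[U_j=b].$$
It is \emph{linked} if there is a permutation $\phi$ of the letters with
$$\nu(U)=\nu_0+[U_j=\phi(U_i)].$$
In the linked case, for each letter $a$ there is $w\in C$ with $w_i=a$, $w_j=\phi(a)$, and $w_k\in\{0,U_k\}$ for $k\ne i,j$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $R\subset V^n$ consist of the words that vanish on $J$ and lie in $\{0,U_k\}$ at each $k\notin J$. Then $\dim R=n-|J|$ and $C\cap R=K_0$, while $R^\perp$ is given by the conditions outside $J$ alone. The space $C\cap R^\perp=(C+R)^\perp$ has dimension $|J|+\nu_0$. Its projection $C_J$ to $V^J$ therefore has dimension $|J|$, and it is self-orthogonal. Moreover $K(U)/K_0$ is the space of words of $C_J$ lying in $\{0,U_j\}$ at each $j\in J$.

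If $|J|=1$ then $C_J=\{0,a\}$, which proves (a). Let $|J|=2$. If $C_J$ has a word of weight one, say $(a,0)$, then all first entries lie in $\{0,a\}$, and so $C_J=\{0,a\}\times\{0,b\}$ for some letter $b$. This is the split case. Otherwise both projections of $C_J$ are bijective, and $C_J$ is the graph of a linear bijection $\phi$ of $V$. This is the linked case.
\end{pf}

\subsection{The LC-orbit is a Quotient of the Set of Flat Transforms}

Let $\Omega$ be the set of flat transforms, which contains $I\cdots I$. By Lemma \ref{planes}, the $i$-line through $B\in\Omega$ contains exactly one other flat transform, which we call $\tau_iB$. Each $\tau_i$ is an involution of $\Omega$.

The same proof shows that there is a unique nonzero $c^i\in C$ with $c^i_j\in\{0,B_j\}$ for all $j\ne i$. Its entry $t_i=c^i_i$ is the letter at the top of the line, so $\tau_iB$ has the letter $B_i+t_i$ at position $i$. Write $c^i_j=A_{ij}B_j$ for $j\neq i$, and $A_{ii}=0$. The relation $\langle c^i,c^j\rangle=0$ gives $A_{ij}=A_{ji}$, so $A$ is the adjacency matrix of a graph $G_B$. For $B=I\cdots I$ we have $G_B=G$.

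\begin{lem}\label{quot}
We have $G_{\tau_kB}=G_B*k$, and any two members of $\Omega$ are connected by the $\tau_i$. The map $B\mapsto G_B$ takes $\Omega$ onto $\Orb(G)$, and all its fibres have the same size.
\end{lem}
\begin{pf}
On passing from $B$ to $\tau_kB$, the word $c^k$ is unchanged. For $i\ne k$, the word $c^i+A_{ik}c^k$ has entry $A_{ik}(B_k+t_k)$ at $k$, entry $(A_{ij}+A_{ik}A_{kj})B_j$ at $j\ne i,k$, and the nonzero entry $t_i+A_{ik}B_i$ at $i$. It is therefore the new $c^i$, and the new graph is $G_B*k$.

Let $B\ne B'$ be flat, and let $D$ be the set of positions where they differ. If $B'_i\ne t_i$ for some $i\in D$, then $\tau_iB$ is closer to $B'$. Otherwise take any $i\in D$. As $c^i\notin K(B')$, there is $j\in D$ with $A_{ij}=1$. The top letter at position $i$ for $\tau_jB$ is $t_i+B_i$, so $\tau_i\tau_jB$ has the letter $t_i=B'_i$ there, and is closer to $B'$. Hence $\Omega$ is connected, and its image is $\Orb(G)$. Finally, $\tau_k$ is a bijection between the fibres over $G'$ and $G'*k$.
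\end{pf}

\section{The Eigenvalue Gap of LC}\label{secGap}

Join each $B\in\Omega$ to $\tau_1B,\ldots,\tau_nB$. For $F:\Omega\to\mathbb R$ define
$$ g_i(B)=F(B)-F(\tau_iB),\qquad LF=\sum_{i=1}^ng_i,\qquad \En(F)=\sum_{B}F(B)\,LF(B)=\frac12\sum_{B}\sum_{i}g_i(B)^2 . $$
Thus $L$ is the Laplacian of the resulting graph, and $\En(F)$ is the sum of the squared differences of $F$ along its edges.

\subsection{Transforms that are Almost Flat}

Let $\Omega'=\{T:\nu(T)=1\}$. For $T\in\Omega'$ and $i\in S(T)$, the other two points of the $i$-line through $T$ form an edge of $\Omega$. Every edge arises from exactly one such pair $(T,i)$. The edges belonging to a given $T$ can be oriented coherently, in the following sense.

\begin{lem}\label{signs}
Let $T\in\Omega'$. For distinct $i,j\in S(T)$, the $ij$-plane through $T$ is linked, with $\nu_0=0$ and $\phi(T_i)=T_j$. Furthermore, at each $i\in S(T)$ the two letters other than $T_i$ can be named $+$ and $-$ in such a way that all these maps $\phi$ preserve names.
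\end{lem}
\begin{pf}
Let $c$ be the nonzero word of $K(T)$. Since $c_i\ne0$ we have $\nu_0=0$. Since $T$ is the top of both its lines in the plane, a split plane would give $\nu(T)=2$. So the plane is linked, and $\phi(T_i)=T_j$.

Choose a letter $e_k\ne T_k$ at every position, and write $w\in V^n$ as $w_k=y_ke_k+z_kT_k$. The function $q(w)=\sum_ky_kz_k$ satisfies
$$q(w+w')=q(w)+q(w')+\langle w,w'\rangle,$$
so it is linear on $C$. It vanishes on $K(T)$, which is the kernel of the map $w\mapsto{\bf y}$ on $C$. Hence there is ${\bf s}\in\GF(2)^n$ such that $q(w)=\sum_ks_ky_k$ for all $w\in C$. Give the name $+$ to the letter $e_k+s_kT_k$.

For a letter $a\ne T_i$, take the word $w$ of Lemma \ref{planes}(b). Its vector ${\bf y}$ has ones exactly at $i$ and $j$, so $z_i+z_j=q(w)=s_i+s_j$. Therefore $a$ is named $+$ iff $\phi(a)$ is.
\end{pf}

Fix such names for each $T$. Let $T^{i+}$ and $T^{i-}$ be the corresponding flat transforms, and put
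$$\delta_i(T)=F(T^{i+})-F(T^{i-}),\qquad\mbox{so that}\qquad \sum_{T\in\Omega'}\sum_{i\in S(T)}\delta_i(T)^2=\En(F).$$

\subsection{A Sum of Squares}

A plane $\Pi$ that meets $\Omega$ does so in a $4$-cycle if it is split, and in a $6$-cycle if it is linked. Let $\alt_\Pi F$ be the alternating sum of $F$ round this cycle. Only its square will matter.

\begin{lem}\label{cycle}
Let $\Pi$ be an $ij$-plane that meets $\Omega$. Then
$$ \sum_{B\in\Pi\cap\Omega}g_i(B)g_j(B)\ -\sum_{\substack{T\in\Pi\cap\Omega'\\ i,j\in S(T)}}\delta_i(T)\delta_j(T)\ =\ (\alt_\Pi F)^2 . $$
\end{lem}
\begin{pf}
Let $f_1,f_2,\ldots$ be the values of $F$ round the cycle, and let $d_k=f_{k+1}-f_k$, with cyclic indices. The first sum is $-\sum_kd_kd_{k+1}$. In a split plane the second sum is empty, by Lemma \ref{signs}. The left-hand side is then $-(d_1+d_3)(d_2+d_4)=(d_1+d_3)^2$, as required.

In a linked plane, number the letters at $i$ and at $j$ so that $\phi$ is the identity. The points of $\Omega'$ are $11,22,33$, and the cycle is
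$$ 12,\ 13,\ 23,\ 21,\ 31,\ 32 . $$
By Lemma \ref{signs}, the term of the second sum at $T=11$ is $(F(21)-F(31))(F(12)-F(13))=d_1d_4$. In the same way $33$ gives $d_2d_5$ and $22$ gives $d_3d_6$. Every product of an odd-numbered and an even-numbered difference now occurs exactly once, so the left-hand side is
$$-(d_1+d_3+d_5)(d_2+d_4+d_6)=(d_1+d_3+d_5)^2 ,$$
where we have used $\sum_kd_k=0$.
\end{pf}

\begin{thm}\label{thmId}
For every graph $G$ and every $F:\Omega\to\mathbb R$,
\begin{equation}\label{identity}
\sum_{B\in\Omega}\bigl(LF(B)\bigr)^2=\En(F)+\sum_{T\in\Omega'}\Bigl(\sum_{i\in S(T)}\delta_i(T)\Bigr)^2+2\sum_{\Pi}(\alt_\Pi F)^2 ,
\end{equation}
where $\Pi$ runs over the planes that meet $\Omega$.
\end{thm}
\begin{pf}
Expand $\sum_B(\sum_ig_i(B))^2-\sum_T(\sum_i\delta_i(T))^2$. The diagonal terms give $2\En(F)-\En(F)$. Group the cross terms for each pair $i<j$ by $ij$-planes. Every such term lies in a plane that meets $\Omega$, and by Lemma \ref{cycle} each of these planes contributes $2(\alt_\Pi F)^2$.
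\end{pf}

\subsection{Mixing on the LC-orbit}

The \emph{LC walk} chooses a vertex uniformly at random and applies LC there.

\begin{thm}\label{thmLC}
For every graph $G$ on $n$ vertices, each nonzero eigenvalue of $L$ is at least $1$, and (\ref{main}) holds. The LC walk on $\Orb(G)$ has gap at least $1/n$. Its lazy version is within total variation distance $\epsilon$ of the uniform distribution after
$$ n^2\ln3+2n\ln(1/\epsilon) $$
steps. The gap is exactly $1/n$ when $G$ is the complete graph and $n\ge3$.
\end{thm}
\begin{pf}
If $LF=\lambda F$ with $F\ne0$, then $\lambda\ge0$, and (\ref{identity}) gives $\lambda^2\ge\lambda$. So $\lambda=0$ or $\lambda\ge1$. As $\Omega$ is connected, the kernel of $L$ consists of the constants, and hence $\sum_B(F(B)-\bar F)^2\le\En(F)$ for all $F$.

Apply this to a function of $G_B$. By Lemma \ref{quot}, dividing by the size of a fibre gives (\ref{main}). The LC walk is symmetric, and its transition matrix is the identity minus $1/n$ times the Laplacian of the orbit. So its gap is at least $1/n$, and the number of steps follows from (\ref{mix}) and $|\Orb(G)|\le3^n$.

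The orbit of the complete graph consists of that graph and the $n$ stars. LC at the centre of a star gives the complete graph, and LC at a leaf has no effect. The function equal to $1$ on one star, $-1$ on another and $0$ elsewhere therefore has Laplacian eigenvalue $1$.
\end{pf}

{\bf Remark:} Take $F$ in (\ref{main}) to be the indicator of a set $\mathcal A$ containing at most half of the orbit. We find that there are at least $|\mathcal A|/2$ pairs $(G',v)$ with $G'\in\mathcal A$ and $G'*v\notin\mathcal A$.

\section{Reversals of Euler Tours}\label{secEuler}

Let $X$ be a connected multigraph with $m$ edges, in which vertex $v$ has degree $2d_v$. Let $\Delta$ be the maximum degree. Loops are allowed, and every edge has two distinguishable half-edges. A \emph{transition system} pairs the half-edges at each vertex, and its $m$ pairs are called \emph{transitions}. It decomposes $X$ into closed trails, or \emph{circuits}. An \emph{Euler tour} is a transition system with one circuit, so a tour has no starting point or direction. In this section $\Omega$ is the set of Euler tours, and $\Omega'$ is the set of transition systems with two circuits.

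A \emph{switch} of a transition system is a set $Q$ of four half-edges, forming two of its transitions at the same vertex. For a tour $B$, one of the other two pairings of $Q$ cuts $B$ into two circuits. The remaining pairing reverses the part of $B$ between the two transitions, and gives a tour $\tau_QB$. Again $Q$ is a switch of $\tau_QB$, and $\tau_Q\tau_QB=B$.

\begin{df}
\emph{Kotzig's walk} chooses one of the $m$ transitions of the current tour uniformly. It then chooses uniformly a second transition at the same vertex, if there is one, and performs the corresponding reversal.
\end{df}

For a switch $Q$ at $v$ put $r_Q=1/(d_v-1)$. The switch is chosen with probability $2r_Q/m$, so the transition matrix of the walk is the identity minus $2L/m$, where now
$$ g_Q(B)=F(B)-F(\tau_QB),\qquad LF=\sum_Qr_Qg_Q,\qquad \En(F)=\frac12\sum_{B}\sum_Qr_Qg_Q(B)^2 . $$

\begin{thm}\label{thmEuler}
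For every connected Eulerian multigraph, each nonzero eigenvalue of $L$ is at least $1$. Kotzig's walk has gap at least $2/m$, and its lazy version is within total variation distance $\epsilon$ of the uniform distribution on Euler tours after
$$ \tfrac12m^2\ln\Delta+m\ln(1/\epsilon) $$
steps.
\end{thm}
\begin{pf}
For $T\in\Omega'$, let $S(T)$ be the set of switches with one transition in each circuit. Fix a direction on each of the two circuits. Both of the other pairings of $Q\in S(T)$ give tours. Let $T^{Q+}$ be the one that pairs incoming with outgoing half-edges, let $T^{Q-}$ be the other, and put $\delta_Q(T)=F(T^{Q+})-F(T^{Q-})$. Each edge $\{B,\tau_QB\}$ of the walk arises from exactly one pair $(T,Q)$. We will show that
\begin{equation}\label{eul}
\sum_{B\in\Omega}\Bigl(\sum_Qr_Qg_Q(B)\Bigr)^2-\sum_{T\in\Omega'}\Bigl(\sum_{Q\in S(T)}r_Q\delta_Q(T)\Bigr)^2\ \ge\ \En(F).
\end{equation}
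Two switches of a transition system are equal, are disjoint, or share one transition. We expand (\ref{eul}) and take these cases in turn.

\emph{Equal switches.} Each edge $\{B,\tau_QB\}$ appears twice in the first sum and once in the second. Its net contribution is $r_Q^2g_Q(B)^2$.

\emph{Disjoint switches $Q,Q'$.} Group the terms according to $Q$, $Q'$ and the transitions outside $Q\cup Q'$. A group involves nine transition systems. If it has any terms then one of the nine is a tour, and cutting this tour at $Q$ and $Q'$ leaves four arcs. There are two possibilities.
\begin{itemize}
\item The switches do not alternate along the tour. Then one arc has both ends in $Q$, one has both ends in $Q'$, and two join $Q$ to $Q'$. A system is a tour iff it closes neither of the first two arcs on itself. The four tours form a $4$-cycle, and no $T$ has both $Q$ and $Q'$ in $S(T)$.
\item The switches alternate. Then all four arcs join $Q$ to $Q'$, and a pairing at either switch is a division of the arcs into two pairs. The system is a tour when the two divisions differ, and has two circuits when they agree. Suppose that both are $12|34$, with arcs $1$ and $3$ directed from $Q$ to $Q'$. The pairing named $+$ is then $14|23$, at $Q$ and also at $Q'$.
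\end{itemize}
These are exactly the split and linked configurations in Lemma \ref{cycle}, with coherent names in the linked case. The calculation there shows that the group contributes $2r_Qr_{Q'}$ times a square.

\emph{Switches sharing a transition.} Their union is a set of six half-edges at a vertex $v$. Group the terms according to this set and the transitions outside it. If a group has any terms then it contains a tour, and cutting this tour at the six half-edges leaves three arcs. Number the arcs and give each a reference direction.

Read each tour of the group in the direction that meets the arcs in cyclic order $1,2,3$, and let $s_k=\pm1$ record the direction in which arc $k$ is traversed. This identifies the tours of the group with the cube $\{\pm1\}^3$. Each of the three switches changes one sign. Write $g_k(s)$ for the difference of $F$ belonging to the $k$th sign.

In a two-circuit system of the group, one arc is closed on itself. Suppose that it is arc $1$, taken in its reference direction, and that the other circuit traverses arcs $2,3$ with signs $+,\sigma$. Put $s=(+,+,\sigma)$. There are two switches joining the circuits. Inserting arc $1$ just before arc $2$ gives $\delta=g_1(s)$. Inserting it just after arc $2$ gives the cyclic order $2,1,3$, which must be read backwards, so that $\delta=g_1(-s)$. The product $g_1(s)g_1(-s)$, as a function on the cube, depends only on $s_2s_3$. The contribution of the group is therefore $(d_v-1)^{-2}$ times
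\begin{equation}\label{cube}
\sum_s\sum_{k\ne l}g_k(s)g_l(s)-\frac12\sum_s\sum_kg_k(s)g_k(-s).
\end{equation}
Compare (\ref{cube}) with $\frac12\sum_s\sum_kg_k(s)^2$, the sum of the squared differences along the edges of the cube. Both quadratic forms are diagonal in the Walsh basis. On a Walsh function of degree $t$ and unit norm, their values are $4t(t-1)-2t(-1)^t$ and $2t$, respectively. For $t=0,1,2,3$ these are $0,2,4,30$ and $0,2,4,6$. So (\ref{cube}) is at least the sum of the squared differences.

An edge $\{B,\tau_QB\}$ with $Q$ at $v$ lies in $d_v-2$ such cubes, one for each further transition at $v$. Adding the three cases, its squared difference receives a coefficient of at least $r_Q^2(1+d_v-2)=r_Q$. This proves (\ref{eul}).

It follows that $\sum_B(LF(B))^2\ge\En(F)$, so every nonzero eigenvalue of $L$ is at least $1$. The walk is connected (\cite{AK}; see Appendix B) and symmetric. Finally $|\Omega|\le\prod_v(2d_v-1)!!\le\Delta^m$, and (\ref{mix}) gives the number of steps.
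\end{pf}

{\bf Remark:} The constant cannot be improved. For two vertices joined by four parallel edges, $L$ is the Laplacian of a $6$-cycle, which has eigenvalue $1$.

\section{Spectra with respect to Subsets of $\{I,H,N\}^n$}\label{secW}

The moves $\tau_i$ do not preserve $\{I,H\}^n$ or $\{H,N\}^n$, so these sets need a different walk. We treat them together, allowing arbitrary weights on the kernels and an arbitrary bound on the peak power.

Let $\pi_1,\ldots,\pi_n$ be probability distributions on the letters, and let $\pi$ be their product. For an integer $r\ge0$ put
$$\Omega_r=\{U:\nu(U)\le r\},\qquad \partial_r=\{U:\nu(U)=r+1\}.$$
By Lemma \ref{peak}, $\Omega_r$ is the set of transforms whose spectrum has peak power at most $2^r$. Assume that $\pi(\Omega_r)>0$, and let $\mu$ be $\pi$ conditioned on $\Omega_r$.

\begin{df}
The \emph{repair walk} chooses a position $i$ uniformly and redraws its letter from $\pi_i$. If the result lies in $\Omega_r$, the step is complete. Otherwise the result is some $T\in\partial_r$. The walk then chooses $j\in S(T)$ and a letter $b\ne T_j$, with probability proportional to $\pi_j(b)$, and puts $b$ at position $j$.
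\end{df}

By Lemma \ref{planes}(a), the second move returns to $\Omega_r$, and undoing the first move is one of its options. We need an inequality for complete multipartite graphs. It rests on the fact that such a graph has only one positive eigenvalue, which is also the starting point of \cite{ALOV}.

\begin{lem}\label{multi}
Let a complete multipartite graph, with at least two parts, have vertex weights $w_i>0$ and real numbers $m_{ij}=m_{ji}$ on its edges. Let $\bar m_i$ be the mean of $m_{ij}$ over the neighbours $j$ of $i$, with weights $w_j$. Then, summing over the edges,
$$ \sum_{\{i,j\}}w_iw_j(m_{ij}-\bar m_i)(m_{ij}-\bar m_j)\ge0 . $$
\end{lem}
\begin{pf}
Adding a constant to all $m_{ij}$ does not change the sum, so assume that $\sum_iw_i\bar m_i=0$. The definition of $\bar m_i$ gives $\sum_{j\sim i}w_j(m_{ij}-\bar m_i)=0$. Using this to expand, the sum equals
$$\sum_{\{i,j\}}w_iw_j(m_{ij}-\bar m_i-\bar m_j)^2-\sum_{\{i,j\}}w_iw_j\bar m_i\bar m_j .$$
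Twice the last sum is $(\sum_iw_i\bar m_i)^2-\sum_{Y}(\sum_{i\in Y}w_i\bar m_i)^2$, where $Y$ runs over the parts. This is at most zero.
\end{pf}

\begin{thm}\label{thmW}
For every $G$, $\pi$ and $r$ with $\pi(\Omega_r)>0$, the repair walk on the support of $\mu$ is reversible w.r.t.\ $\mu$, and has gap at least $1/n$.
\end{thm}
\begin{pf}
First suppose that all $\pi_i(a)$ are positive. Let $P$ be the transition matrix, and put $LF=n(F-PF)$. Extend any $F:\Omega_r\to\mathbb R$ to $\partial_r$ by letting $F(T)$ be the expected value of $F$ after the repair of $T$.

Call a line \emph{active} if it meets $\Omega_r$. An active line lies in $\Omega_r\cup\partial_r$, and the active lines through $T\in\partial_r$ are those with direction in $S(T)$. On an active $i$-line let $D_iF$ be $F$ minus its $\pi_i$-mean over the line, and elsewhere let $D_iF=0$. Then
$$ \sum_iD_iF=LF\ \mbox{ on }\Omega_r,\qquad\qquad \sum_iD_iF=0\ \mbox{ on }\partial_r . $$
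Write $(\cdot,\cdot)$ for the inner product with weights $\pi$ on $\Omega_r\cup\partial_r$. It follows that $\sum_{\Omega_r}\pi F'LF=\sum_i(D_iF',D_iF)$ for all $F,F'$. So the walk is reversible and $L$ is positive semidefinite. It also follows that
\begin{equation}\label{wexp}
\sum_{\Omega_r}\pi\,(LF)^2=\sum_{\Omega_r}\pi\,FLF+2\sum_{i<j}(D_iF,D_jF).
\end{equation}
We show that the last sum is non-negative, by dividing it among the $ij$-planes.

If all six lines of a plane are active, then $D_i$ and $D_j$ act on it as commuting orthogonal projections, and its contribution is non-negative. If none is active, its contribution is zero. By Lemma \ref{planes}(b), the only other planes are the split planes with $\nu_0=r$. Each has a unique point $W$ with $\nu(W)=r+2$, and we collect all the planes with the same $W$.

For $i\in S(W)$, the map $c\mapsto[c_i\ne0]$ is a nonzero linear functional on $K(W)$. The $ij$-plane through $W$ has $\nu_0=r$ iff $i$ and $j$ give distinct nonzero functionals. These pairs $i\sim j$ are the edges of a complete multipartite graph on $S(W)$, with at least two parts. Let $W^{ia}$ be $W$ with a letter $a\ne W_i$ put at position $i\in S(W)$. By Lemma \ref{planes}(a), $W^{ia}\in\partial_r$, and $S(W^{ia})$ is the set of neighbours of $i$.

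Put $w_i=1-\pi_i(W_i)$ and $\theta_i=w_i/(1-w_i)$. Let $\rho_i$ be $\pi_i$ conditioned on the letters other than $W_i$. For $i\sim j$, only the four points $(a,b)$ with $a\ne W_i$ and $b\ne W_j$ contribute to the plane. Such a point has weight $\pi(W)\theta_i\theta_j\rho_i(a)\rho_j(b)$. On these four points decompose
$$ F(a,b)=m_{ij}+u_{ij}(a)+u_{ji}(b)+z_{ij}(a,b), $$
where each of the last three terms has mean zero in each of its arguments, under $\rho_i$ and $\rho_j$. Let a bar denote the mean over the neighbours $j$ of $i$, with weights $w_j$. The repair rule gives $F(W^{ia})=\bar m_i+\bar u_i(a)$. Hence, at $(a,b)$,
\begin{align*}
D_jF&=u_{ji}(b)+z_{ij}(a,b)+(1-w_j)\bigl(m_{ij}-\bar m_i+u_{ij}(a)-\bar u_i(a)\bigr),\\
D_iF&=u_{ij}(a)+z_{ij}(a,b)+(1-w_i)\bigl(m_{ij}-\bar m_j+u_{ji}(b)-\bar u_j(b)\bigr).
\end{align*}
Multiply these, and let $\mathbb E$ denote the mean under the $\rho$'s. The four components are orthogonal and $\theta_j(1-w_j)=w_j$, so the total contribution of $W$ is $\pi(W)$ times
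$$ \sum_{\{i,j\}}\theta_i\theta_j\,\mathbb E\,z_{ij}^2\ +\ \sum_i\theta_i\sum_{j\sim i}w_j\,\mathbb E\,u_{ij}(u_{ij}-\bar u_i)\ +\ \sum_{\{i,j\}}w_iw_j(m_{ij}-\bar m_i)(m_{ij}-\bar m_j). $$
The first term is non-negative. In the second, the inner sum equals $\sum_{j\sim i}w_j\,\mathbb E\,(u_{ij}-\bar u_i)^2$. The third is non-negative by Lemma \ref{multi}.

Thus (\ref{wexp}) shows that every nonzero eigenvalue of $L$ is at least $1$. The walk is connected, because a positive $\nu$ can always be lowered by changing one letter, and $\Omega_0$ is connected by Lemma \ref{quot}. We obtain
$$ \mathrm{Var}_\mu F\le\frac n2\sum_{B,B'}\mu(B)P(B,B')\bigl(F(B)-F(B')\bigr)^2 . $$

If some weights vanish, approximate $\pi$ by positive product distributions. The numbers $\mu(B)P(B,B')$ converge to their values for $\pi$. Indeed, if $\mu(B)=0$ they tend to zero, and if $\mu(B)>0$ then every repair that can follow $B$ has the option of undoing the first move, which has positive weight. Both reversibility and the last inequality pass to the limit.
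\end{pf}

{\bf Remark:} The proof is not confined to binary structures. Given any even delta-matroid, use two letters at each position, and let $\nu(W)$ be the Hamming distance from the set $W$ to the nearest feasible set. The values of $\nu$ on a line differ by exactly one, so every plane is split or linked. The symmetric differences of $W$ with its nearest feasible sets are the bases of a matroid, and its independent pairs form the required complete multipartite graph. The exchange axiom gives connectivity. So Theorem \ref{thmW} also holds for every even delta-matroid.

\section{Approximate Enumeration}\label{secCount}

A \emph{fully polynomial randomised approximation scheme} (FPRAS) estimates a quantity to within a factor $1\pm\epsilon$, with probability at least $3/4$, in time polynomial in $1/\epsilon$ and the size of the input. The two interlace polynomials of \cite{ABS,AH} are
$$ q(G;x)=\sum_{U\in\{I,H\}^n}(x-1)^{\nu(U)},\qquad Q(G;x)=\sum_{U\in\{I,H,N\}^n}(x-2)^{\nu(U)} . $$

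\begin{thm}\label{thmCount}
Each of the following quantities has an FPRAS.
\begin{enumerate}
\item[(a)] The sum $Z_r=\sum_{\nu(U)\le r}\prod_i\lambda_i(U_i)$, given $G$, $r$ and rational weights $\lambda_i(a)\ge0$. This includes the numbers of flat spectra w.r.t.\ $\{I,H\}^n$, $\{H,N\}^n$ and $\{I,H,N\}^n$.
\item[(b)] The values $q(G;x)$ for rational $1\le x\le2$, and $Q(G;x)$ for rational $2\le x\le3$.
\item[(c)] The size of the LC-orbit of a graph.
\item[(d)] The number of Euler tours of an undirected multigraph.
\end{enumerate}
\end{thm}
\begin{pf}
(a) We may assume that every position allows some letter of positive weight. Start from any allowed word $U$. While some $i\in S(U)$ allows another letter, change to it, which lowers $\nu$. At the end, $K(U)$ is supported on positions with only one allowed letter, and so lies in $K(U')$ for every allowed $U'$. Thus $\nu(U)$ is minimal. Either $Z_r=0$, or we have a starting point for the repair walk with $\pi_i$ proportional to $\lambda_i$. A step needs only linear algebra over $\GF(2)$, and $\ln(1/\mu_{\min})$ is polynomial in the size of the input. By Theorem \ref{thmW} and (\ref{mix}) we can sample from $\mu$ in polynomial time. Conditioning on a letter amounts to setting two weights to zero, so Appendix A applies.

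(b) Give weight $1$ to the letters in use. For $0\le y\le1$,
$$\sum_Uy^{\nu(U)}=y^nZ_n+\sum_{r=0}^{n-1}(y^r-y^{r+1})Z_r ,$$
and all coefficients are non-negative. Estimate each $Z_r$, using medians of repeated runs to reduce the probability of failure.

(c) By Lemma \ref{quot}, $|\Orb(G)|$ is the number of flat transforms divided by the size of a fibre. This size is Bouchet's index of $G$, which is computable in polynomial time \cite{Bou93,DHW}.

(d) One tour can be found efficiently if any exists, and Theorem \ref{thmEuler} then gives a sampler. The tours containing a prescribed transition are the tours of the multigraph in which its two half-edges are moved to a new vertex of degree two. So we can also sample after conditioning on transitions, and Appendix A applies.
\end{pf}

\section{Conclusion}

The identity (\ref{identity}) gives the best possible eigenvalue gap for Local Complementation on an arbitrary graph. The same mechanism gives the best possible constant for reversals of Euler tours, and a related expansion covers weighted transforms of bounded peak power. The flat spectra and the LC-orbit of any quadratic boolean function can therefore be sampled, and approximately enumerated, in polynomial time.

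Although the gaps are sharp, we do not claim that the resulting mixing times are. For a disjoint union of triangles the LC walk needs order $n\log n$ steps, since almost every triangle must be visited. This leaves the following question.
\begin{center}
\emph{Does the lazy LC walk mix in $O(n\log n)$ steps on every orbit?}
\end{center}

\section{Appendix A - From Sampling to Counting}

We recall the reduction of Jerrum, Valiant and Vazirani \cite{JVV}. Suppose that an object is determined by at most $k$ successive choices, each with at most $s$ options. Let $Z$ be the total weight of all objects. Suppose that, after conditioning on any feasible initial choices, we can sample with probability proportional to weight, to total variation error $\eta$, in time polynomial in the input size and $1/\eta$.

At each stage draw $M=O(k^2s^2\epsilon^{-2}\log(2ks))$ samples, and fix the most frequent option for the next choice. Its observed frequency is at least $1/s$. For exact samples, Hoeffding's inequality shows that, with probability at least $7/8$, all observed frequencies at all stages are within $\epsilon/(4ks)$ of the true conditional probabilities. The true probability of each fixed option is then within a factor $1\pm\epsilon/(4k)$ of its frequency. The product of these probabilities is the weight of the final object divided by $Z$. Dividing that weight by the product of the frequencies therefore estimates $Z$ to within a factor $1\pm\epsilon$. Taking $\eta=1/(8kM)$ adds at most $1/8$ to the probability of failure.

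For transforms the choices are the letters, so $k=n$ and $s=3$. For Euler tours each choice is the partner of the first unpaired half-edge, so $k=m$ and $s\le\Delta$.

\section{Appendix B - Reversals Connect the Euler Tours}

Write two distinct tours $B,B'$ as sequences beginning with the same directed edge. Suppose that their longest common initial part ends at a vertex $v$, which $B'$ leaves by the half-edge $h$. We show how to lengthen the common part.

If $B$ later enters $v$ through $h$, reverse the part of $B$ from the point of disagreement to that entry. Otherwise the rest of $B$ consists of a closed trail $\alpha$ at $v$, followed by a trail $\beta$ that begins with $h$. The rest of $B'$ begins in $\beta$ and eventually passes from an edge of $\beta$ to an edge of $\alpha$. It does so at a vertex $u$, which it enters by a half-edge other than $h$. Hence $B$ visits $u$ both on $\alpha$ and after traversing the edge of $h$. Reversing the part between these two visits keeps the common part and changes the direction of that edge, so the first case now applies.

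\end{document}
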